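\documentclass[leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\B{\mathcal B}
\def\cont{\mathscr C}
\def\d{\partial}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Finite time extinction of a perfect fluid]{Finite time extinction of a perfect fluid by a spatially localized feedback}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the incompressible Euler equations in a smooth bounded domain of $\R^d$, $d\ge2$. The force is supported in an arbitrarily small open set which meets each component of the boundary. We construct a continuous, time independent feedback law for which the rest state is stable, and for which every sufficiently regular initial datum, of any size, yields a unique global solution that vanishes identically after a finite time. The geometric condition is necessary. The proof combines a sublinear damping, acting only in the control zone, with a potential flow which carries the fluid through that zone. The phase of this flow is read in the velocity field itself.
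\end{abstract}
\maketitle

\section{Introduction}

We consider the incompressible Euler equations in a bounded connected open set $\Omega\subset\R^d$, $d\ge 2$, with $\cont^\infty$ boundary and outer normal $n$,
\begin{equation}\label{eq:euler}
\d_tu+u\cdot\nabla u+\nabla p=F(u),\quad \Div u=0\ \text{ in }\R_+\times\Omega,\qquad u\cdot n=0\ \text{ on }\R_+\times\d\Omega,
\end{equation}
with initial datum
\begin{equation}\label{eq:ci}
u_{\mid t=0}=u_0.
\end{equation}
The force $F(u)$ depends only on the present velocity field, and it must vanish outside a given set $\omega$. We ask whether $F$ can be chosen continuous, in such a way that the rest state is stable and every solution reaches it in finite time.

The corresponding open loop question is well understood. Exact controllability of the Euler equations was proved by Coron \cite{Co96} for $d=2$ and by Glass \cite{Gl00} for $d=3$, by the return method. In finite dimension, local controllability leads under mild assumptions to stabilization in finite time \cite{Co95}. The feedback must then in general depend on time, because of topological obstructions \cite{Br83}. Stabilization in finite time has since been obtained for hyperbolic systems in one space dimension \cite{PR14} and, with time dependent laws, for the heat, viscous Burgers and Navier--Stokes equations \cite{CN17,CX21,Xi20}.

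For the Euler equations, the closest results are those of Coron \cite{Co99} in simply connected planar domains and of Glass \cite{Gl05} in multiply connected ones. They provide stationary boundary feedbacks under which the fluid tends to rest as $t\to\infty$; see also \cite{Ne13} for controlled flows in a strip. To our knowledge, extinction in finite time under a continuous feedback has remained open in every dimension, including $d=2$.

Our starting point is the work of Besse, Carles and Ervedoza \cite{BCE} on scalar conservation laws. The nonnegative solutions of
\begin{equation}\label{eq:ode}
\dot a=-a^{1-\alpha},\qquad 0<\alpha<1,
\end{equation}
vanish in finite time. It is shown in \cite{BCE} that this property persists when the damping acts only on a small set, provided that transport brings the whole solution to that set, and that the damping can then be viewed as a feedback. It is also shown there that one only gets algebraic decay when the transport speed vanishes at the origin. A fluid at rest is in this second situation, so the feedback has to produce the transport as well as the damping.

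\begin{assumption}\label{hyp:omega}
The set $\omega$ is a relatively open subset of $\overline\Omega$ which meets every connected component of $\d\Omega$.
\end{assumption}

\subsection{Cauchy problem}
We fix an integer $s>d/2+2$ and set $r=s-1$. We write $H^k$ for $H^k(\Omega;\R^d)$, $\|\cdot\|_k$ for its norm, and
\[
V^k=\{v\in H^k:\ \Div v=0,\ v\cdot n=0\text{ on }\d\Omega\}.
\]
The Leray projector $P$ maps $H^k$ continuously onto $V^k$, and its kernel consists of the gradients.

\begin{definition}[Feedback and notion of solution]
A \emph{stationary feedback supported in $\omega$} is a continuous map $F:V^s\to H^{s-1}$ such that $F(0)=0$ and $\supp F(u)\subset\omega$ for all $u$. A \emph{solution} of \eqref{eq:euler} on a time interval $I$ is a function $u\in\cont^0(I;V^s)\cap\cont^1(I;V^{s-1})$ such that $\d_tu+P(u\cdot\nabla u)=PF(u)$.
\end{definition}

The force thus has the regularity of the other terms of the equation. Our feedback is not Lipschitz continuous, so existence and forward uniqueness are part of what must be proved.

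\subsection{Extinction results}

\begin{theorem}[Finite time extinction]\label{thm:main}
Let Assumption~\ref{hyp:omega} hold. There exists a stationary feedback $F$ supported in $\omega$ with the following properties.
\begin{itemize}
\item[$(i)$] For every $u_0\in V^s$, the problem \eqref{eq:euler}--\eqref{eq:ci} has a unique maximal forward solution, and this solution is defined on $\R_+$.
\item[$(ii)$] There exists $T=T(u_0)<\infty$ such that $u(t)=0$ for all $t\ge T$.
\item[$(iii)$] For every $R_0>0$ there exists $C>0$ such that, if $\|u_0\|_s\le R_0$,
\[
\sup_{t\ge0}\|u(t)\|_s\le C\|u_0\|_s^{1/5}.
\]
\end{itemize}
\end{theorem}

A single law works for all data, and there is no restriction on the topology of $\Omega$. The next statement shows that two features of the theorem cannot be improved.

\begin{proposition}[Obstructions]\label{prop:sharp}
Let $u$ solve \eqref{eq:euler}--\eqref{eq:ci} on $[0,T]$, with $F(u)$ replaced by any $f\in\cont^0([0,T];H^{s-1})$ vanishing outside a relatively open set $\omega\subset\overline\Omega$. Assume that $u(T)=0$.
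\begin{itemize}
\item[$(i)$] If $\omega$ misses a component $\Sigma$ of $\d\Omega$, then $u_0$ has zero circulation along every loop in $\Sigma$.
\item[$(ii)$] If $\curl u_0(x_0)\ne0$, then $T\sup_{t\le T}\|u(t)\|_{L^\infty}\ge\dist(x_0,\omega)$.
\end{itemize}
\end{proposition}

By $(i)$, Assumption~\ref{hyp:omega} is necessary for Theorem~\ref{thm:main}. By $(ii)$, if $\omega$ is not dense, stability forces the extinction time to be unbounded on every neighborhood of $0$, whatever the feedback.

Let us describe the proof of Theorem~\ref{thm:main}. The feedback creates a periodic flow, potential outside $\omega$, whose amplitude dominates the rest of the velocity. That rest is split into finitely many transported pieces. The flow brings each piece in turn into $\omega$, where a sublinear damping extinguishes it. This is the mechanism of \cite{BCE}, with a damping coefficient that depends on a Sobolev norm instead of the pointwise value, in order to preserve regularity. The flow and the splitting come from the return method \cite{Co96,Gl00,CMS20}, and the idea of adjusting the amplitude to the size of the state comes from \cite{Co99}.

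Since the law is stationary, the pieces, the amplitude and the phase must be recovered from the velocity alone. We record them in a small ball of $\omega$. The phase is the delicate point: it must be a continuous function of the state which keeps increasing for as long as the fluid moves. We obtain it from an elementary function on $\ell^2$ with no critical point (Lemma~\ref{lem:clock}), in the spirit of Kakutani's observation \cite{Ka43} that fixed point obstructions disappear in infinite dimension.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} gathers the transport estimates and the geometric constructions. The feedback is defined in Section~\ref{sec:feedback}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof} and Proposition~\ref{prop:sharp} in Section~\ref{sec:sharp}. Section~\ref{sec:open} lists some questions left open.

\section{Transport estimates and geometric preliminaries}\label{sec:prelim}

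\subsection{The linear equation}
We view $\curl v$ as the matrix $(\d_lv_i-\d_iv_l)_{i,l}$, and $(\nabla b)^Tv$ is the vector $(\sum_l v_l\d_ib_l)_i$. Set
\begin{equation}\label{eq:B}
\B(b,v)=P\big((\curl v)b\big)=P\big(b\cdot\nabla v+(\nabla b)^Tv\big).
\end{equation}
The two fields inside $P$ differ by $\nabla(b\cdot v)$. We have $\B(u,u)=P(u\cdot\nabla u)$ and $\B(b,v)=\B(b,Pv)$. In this subsection, $b$ is tangent to $\d\Omega$ but need not be divergence free, and $\Psi(t,t')$ denotes its flow from time $t'$ to time $t$.

\begin{lemma}\label{lem:linear}
Let $b\in L^\infty(0,T;H^s)$ with $b\cdot n=0$, and let $k\in\{r,s\}$. For $v(0)\in V^k$ and $f\in L^1(0,T;V^k)$, the equation $\d_tv+\B(b,v)=f$ has a unique solution $v\in\cont^0([0,T];V^k)$. Its norm is absolutely continuous, and
\begin{equation}\label{eq:energy}
\Big|\frac{d}{dt}\|v\|_k\Big|\le C\big(\|b\|_r\|v\|_k+\|b\|_k\|v\|_r\big)+\|f\|_k.
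\end{equation}
If $v(0)=0$ and $f=P\xi$ with $\xi\in L^1(0,T;H^r)$, then $v(t)=P\tilde\xi(t)$, where $\tilde\xi(t)\in H^r$ is supported in the closure of $\bigcup_{t'\le t}\Psi(t,t')(\supp\xi(t'))$.
\end{lemma}

\begin{proof}
For the equation $\d_tv+b\cdot\nabla v=f$ in $H^k$, existence, uniqueness and \eqref{eq:energy} are classical, since $b$ is tangent to the boundary and $r>d/2+1$; see \cite{BB74,BdV88}. For $v\in V^k$, set
\[
\mathcal L(b,v)=\B(b,v)-b\cdot\nabla v=P\big((\nabla b)^Tv\big)-(I-P)(b\cdot\nabla v).
\]
The curl of $(\nabla b)^Tv$ and the divergence of $b\cdot\nabla v$ are sums of products of first derivatives of $b$ and $v$. On $\d\Omega$ we have $(b\cdot\nabla v)\cdot n=-v\cdot(b\cdot\nabla n)$. Elliptic regularity and the product estimates give
\[
\|\mathcal L(b,v)\|_k\le C\big(\|b\|_r\|v\|_k+\|b\|_k\|v\|_r\big).
\]
We can therefore solve $\d_tv+b\cdot\nabla v+\mathcal L(b,Pv)=f$ in $H^k$. The function $v'=(I-P)v$ satisfies $\d_tv'+(I-P)(b\cdot\nabla v')=0$ and $v'(0)=0$, so it vanishes by the $L^2$ energy estimate. This proves existence and \eqref{eq:energy}. Uniqueness also follows from the $L^2$ estimate.

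For the last assertion, solve $\d_t\tilde\xi+b\cdot\nabla\tilde\xi+(\nabla b)^T\tilde\xi=\xi$, $\tilde\xi(0)=0$, in $H^r$. The support property is read along the characteristics. By \eqref{eq:B}, $P\tilde\xi$ solves the same problem as $v$.
\end{proof}

\begin{lemma}\label{lem:damped}
Let $b\in\cont^0([0,T];H^s)$ with $b\cdot n=0$, and $v\in\cont^0([0,T];V^s)$. Assume that $\d_tv+\B(b,v)=-gv$ on the set $\{t:v(t)\ne0\}$, where $g=g(t)\ge0$ is continuous on that set. Then $v$ remains zero after its first zero. Before that time, for $k\in\{r,s\}$,
\begin{equation}\label{eq:damped}
\frac{d}{dt}\|v\|_k+g\|v\|_k\le C\big(\|b\|_r\|v\|_k+\|b\|_k\|v\|_r\big).
\end{equation}
In particular $gv$, extended by zero, belongs to $L^1(0,T;V^s)$.
\end{lemma}

\begin{proof}
On each component of $\{v\ne0\}$, apply \eqref{eq:energy} to $e^{\int g}v$. This gives \eqref{eq:damped}. By Gronwall's lemma with $k=r$, the left endpoint of a component cannot be a zero of $v$.
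\end{proof}

\subsection{A periodic flow through the control zone}
Push $\d\Omega$ slightly inwards near one point of $\omega$ on each of its components. We obtain a smooth connected open set $\mathcal O\subset\Omega$ such that
\[
\omega_1=\overline\Omega\setminus\overline{\mathcal O}
\]
meets every component of $\d\Omega$ and satisfies $\overline{\omega_1}\subset\omega$. Fix two open balls $D$ and $D'$ whose closures are disjoint and contained in $\omega_1\cap\Omega$. Fix also $\chi\in\cont^\infty(\overline\Omega)$, equal to $0$ on $D$ and to $1$ outside a compact subset of $\omega_1\cap\Omega$.

The next lemma is a form of the constructions of \cite{Co96,Gl00}. We include the proof.

\begin{lemma}\label{lem:flow}
There exist
\begin{itemize}
\item fields $\psi_1,\dots,\psi_q\in\cont_c^\infty(D';\R^d)$ and a smooth $1$-periodic map $\gamma:\R\to\R^q$,
\item functions $\zeta_1,\dots,\zeta_N\in\cont^\infty(\overline\Omega)$ with $\sum\zeta_j=1$,
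\item nonempty open intervals $I_0<I_1<\dots<I_N$, with disjoint closures in $(0,1)$,
\end{itemize}
with the following property. For $c\in\R^q$, set $\psi_c=\sum c_i\psi_i$ and $Y_c=P\psi_c$. The flow $\Phi(\tau)$ of $\chi Y_{\gamma(\tau)}$, with $\Phi(0)=\mathrm{Id}$, is $1$-periodic and satisfies
\[
\Phi(\tau)=\mathrm{Id}\ \text{ for }\tau\in\overline{I_0},\qquad \Phi(\tau)(\supp\zeta_j)\subset\omega_1\ \text{ for }\tau\in\overline{I_j},\ 1\le j\le N.
\]
\end{lemma}

\begin{proof}
Let $\mathcal Y=P\,\cont_c^\infty(D';\R^d)$ and $x\in\overline\Omega\setminus\omega_1$. We first show that the values $Y(x)$, $Y\in\mathcal Y$, fill $\R^d$ if $x\in\Omega$, and fill the tangent space to $\d\Omega$ if $x\in\d\Omega$.

Let $a\in\R^d$ be orthogonal to all these values. By the $W^{2,p}$ estimate for the Neumann problem with $p>d$, there is $G\in L^{p'}(\Omega)$ such that
\[
a\cdot\nabla\vartheta(x)=\int_\Omega G\,\Delta\vartheta\quad\text{for all }\vartheta\in\cont^\infty(\overline\Omega)\text{ with }\d_n\vartheta=0.
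\]
The function $G$ is harmonic in the connected set $\Omega\setminus\{x\}$. If $\psi\in\cont_c^\infty(D';\R^d)$, then $P\psi=\psi-\nabla\vartheta$ with $\Delta\vartheta=\Div\psi$ and $\d_n\vartheta=0$, so $\int G\Div\psi=0$. Thus $G$ is constant in $D'$, hence in $\Omega\setminus\{x\}$. It follows that $a\cdot\nabla\vartheta(x)=0$ for all $\vartheta$ as above. Therefore $a=0$ if $x\in\Omega$, and $a$ is normal to $\d\Omega$ if $x\in\d\Omega$.

Consider the group generated by the flows of the fields $\chi Y$, $Y\in\mathcal Y$. Let $Z\subset\overline\Omega$ be the set of points whose orbit misses $\omega_1$. It is closed and invariant. By the above and the inverse function theorem, $Z\cap\Omega$ is open in $\Omega$ and $Z\cap\d\Omega$ is open in $\d\Omega$. Since $\omega_1$ meets $\Omega$ and each component of $\d\Omega$, the set $Z$ is empty.

By compactness, there are elements $\Phi_1,\dots,\Phi_N$ of the group such that the sets $\Phi_j^{-1}(\omega_1)$ cover $\overline\Omega$. Let $(\zeta_j)$ be a subordinate partition of unity. The $\Phi_j$ involve finitely many fields $P\psi_i$. We define $\gamma$ on $[0,1]$ as follows: rest during $I_0$; then, for each $j$, run the flows which compose $\Phi_j$, rest during $I_j$, and undo these flows in reverse order. Each flow is run with a smooth, compactly supported speed.
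\end{proof}

We call the sets $I_j+\ell$, $\ell\in\Z$, the \emph{windows of index $j$}, and we set
\[
\beta_j(\tau)=\dist\big(\tau,\R\setminus(I_j+\Z)\big),\qquad 0\le j\le N.
\]

\subsection{Localization and storage}

\begin{lemma}\label{lem:operators}
There are linear operators
\[
Q:V^k\to H^k,\qquad J:(V^k)^{N+1}\to V^k,\qquad R:V^k\to(V^k)^{N+1},
\]
bounded for both $k=r$ and $k=s$, such that:
\begin{itemize}
\item[$(i)$] $\supp Qv\subset\omega$ for all $v$, and $PQv=v$ whenever $v_{\mid\mathcal O}$ is a gradient;
\item[$(ii)$] $J$ takes its values among the fields supported in $D$, $RJ=I$, and $Rv=0$ whenever $v_{\mid D}$ is a gradient.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\nabla p_v$ be the gradient part of the Helmholtz decomposition of $v$ in $\mathcal O$, with $p_v$ of mean zero. Let $\tilde p_v\in H^{k+1}(\Omega)$ be its image under a fixed extension operator. Take $\kappa\in\cont^\infty(\overline\Omega)$ supported in $\omega$ and equal to $1$ on $\overline{\omega_1}$, and set $Qv=\kappa(v-\nabla\tilde p_v)$. If $v_{\mid\mathcal O}$ is a gradient, then $v-\nabla\tilde p_v$ vanishes in $\mathcal O$, so that $Qv=v-\nabla\tilde p_v$. This proves $(i)$.

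Let $B_0$ be an open ball containing $\overline\Omega$. Extend $v\in V^k$ linearly to a field $\tilde v\in H^k(\R^d;\R^d)$ supported in $B_0$. On each component $\mathcal C$ of $B_0\setminus\overline\Omega$, the function $\Div\tilde v$ belongs to $H_0^{k-1}(\mathcal C)$, and it has mean zero because $v\cdot n=0$. The Bogovskii operator \cite[Section~III.3]{Ga11} provides a field in $H^k_0(\mathcal C;\R^d)$ with this divergence. Subtracting these fields from $\tilde v$, we get a divergence free extension $\mathcal Ev$ supported in $\overline{B_0}$.

Let $a_1,\dots,a_{N+1}$ be homotheties mapping $\overline{B_0}$ onto disjoint closed balls in $D$. The operators
\[
J(v_1,\dots,v_{N+1})=\sum_i(\mathcal Ev_i)\circ a_i^{-1},\qquad (Rv)_i=P\big((v\circ a_i)_{\mid\Omega}\big)
\]
satisfy $(ii)$.
\end{proof}

We set
\[
W^k=V^k\cap\ker R,\qquad \Pi=(I-JR)P=P(I-JRP).
\]
Then $\Pi$ is a bounded projector from $H^k$ onto $W^k$. If $b$ vanishes on $D$, then $\B(b,v)$ is a gradient in $D$, and so $R\B(b,v)=0$.

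\subsection{The phase}
We denote by $|\cdot|$ the norm of the real space $\ell^2$, indexed by $l\ge1$. For $z\in\ell^2$, let $[z]$ be the sequence with entries $\max(-2,\min(2,z_l))$.

\begin{lemma}\label{lem:clock}
There exist a Lipschitz function $\Theta\in\cont^1(\ell^2;\R)$ and a locally Lipschitz map $X:\ell^2\to\ell^2$ such that, for all $z$,
\[
\langle\nabla\Theta(z),X(z)\rangle=1,\qquad |X(z)|\le1+|z|,\qquad\langle\nabla\Theta(z),[z]-z\rangle=0.
\]
\end{lemma}

\begin{proof}
Let $h$ be smooth and odd, with $0\le h'\le1$, $h'=1$ on $[-1,1]$ and $h'=0$ outside $(-2,2)$. Set
\[
\Theta(z)=\sum_{l\ge1}\frac{h(z_l)}{l}.
\]
Its gradient $(h'(z_l)/l)_l$ is bounded and Lipschitz, and the last identity is clear. If $\mu$ is the number of indices with $|z_l|>1$, then $\mu\le|z|^2$ and
\[
|\nabla\Theta(z)|^2\ge\sum_{l>\mu}\frac1{l^2}\ge\frac1{1+|z|^2}.
\]
We take $X=\nabla\Theta/|\nabla\Theta|^2$.
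\end{proof}

\section{Construction of the feedback}\label{sec:feedback}

\subsection{Coordinates}
The orthogonal complement of $(W^s)^N\times\{0\}$ in $(V^s)^{N+1}$ is a separable Hilbert space of infinite dimension. Fix an isomorphism $\iota$ from $\R\times\R^q\times\ell^2$ onto it. For $k\in\{r,s\}$ and
\[
U=(v_0,\dots,v_N,m,c,y)\in\mathcal X^k:=(W^k)^{N+1}\times\R\times\R^q\times\ell^2,
\]
we define
\begin{equation}\label{eq:coord}
SU=J\big((v_1,\dots,v_N,0)+\iota(m,c,y)\big),\qquad \mathcal TU=\sum_{j=0}^Nv_j+Y_c+SU.
\end{equation}
Since $Y_c$ is a gradient in $D$, we have $R\mathcal TU=(v_1,\dots,v_N,0)+\iota(m,c,y)$. Given $u\in V^s$, the equation $R\mathcal TU=Ru$ thus determines all the components of $U\in\mathcal X^s$ except $v_0$. The equation $\mathcal TU=u$ then determines $v_0\in W^s$. Hence $\mathcal T:\mathcal X^s\to V^s$ is an isomorphism.

The map $\mathcal T:\mathcal X^r\to V^r$ is bounded. It is also injective: if $\mathcal TU=0$, then $(v_1,\dots,v_N,0)=-\iota(m,c,y)$ belongs to $(V^s)^{N+1}$, so that $U\in\mathcal X^s$.

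The $v_j$ are the pieces to be extinguished, $Y_c$ is the flow which carries them, $m$ is its amplitude, and $y$ encodes its phase. For $u=\mathcal TU$ we set
\begin{equation}\label{eq:b}
w=\sum_{j=0}^Nv_j,\qquad b=\chi u=\chi(w+Y_c),\qquad E_k=\sum_{j=0}^N\|v_j\|_k,\qquad E=E_r.
\end{equation}
The field $b$ is tangent to $\d\Omega$, vanishes on $D$, and satisfies $\|b\|_k\le C(E_k+|c|)$.

\subsection{The closed loop system}
Let $\Lambda,L,K,M\ge1$ be constants, to be fixed in Subsection~\ref{sec:strategy}. Set
\[
\nu=E+E^{1/5},\qquad\rho=\nu+|m|+|c|+|y|,\qquad A=M\rho+\rho^{-1/2}.
\]
Note that $A\ge1$ and $A\ge|m|$. Let $\varphi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,+\infty]$. When $m>0$, we define the phase and the damping coefficients by
\[
\tau=\Theta(y/m),\qquad g_j=\Lambda\,\varphi\Big(\frac m{L\nu}\Big)\,m\,\beta_j(\tau)\Big(\|v_j\|_r^{-1/2}+\|v_j\|_r^{1/2}\Big).
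\]
The first power is the sublinear damping. The second one makes the time needed to extinguish $v_j$ independent of its size, as in \cite{Po12}. We prescribe the dynamics
\begin{align}
\d_tv_0&=-\B(b,v_0)-g_0v_0+\sum_{j=1}^N(I-\Pi Q)(g_jv_j),\label{eq:v0}\\
\d_tv_j&=-\B(b,v_j)-g_jv_j+\Pi(\zeta_j\,g_0v_0),\qquad 1\le j\le N,\label{eq:vj}\\
\dot m&=-Am+AK\nu,\label{eq:m}\\
\dot c&=-Ac+\varphi(m/\nu)\big(AK\nu\,\gamma(\tau)+m^2\gamma'(\tau)\big),\label{eq:c}\\
\dot y&=-Ay+\varphi(m/\nu)\big(AK\nu\,[y/m]+m^2X(y/m)\big).\label{eq:y}
\end{align}
We use the following conventions. All terms containing $\varphi$ are zero if $m\le0$, and $m/0=+\infty$ if $m>0$. We set $g_j=0$ if $v_j=0$. All right hand sides are zero if $U=0$. We write \eqref{eq:v0}--\eqref{eq:y} as $\dot U=\mathcal G(U)$, and we call \emph{solution} a function of class $\cont^0$ in $\mathcal X^s$ and $\cont^1$ in $\mathcal X^r$ which satisfies it.

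\begin{lemma}\label{lem:feedback}
The map $\mathcal G:\mathcal X^s\to\mathcal X^r$ is continuous. There is a stationary feedback $F$ supported in $\omega$ such that $u=\mathcal TU$ solves \eqref{eq:euler} if and only if $U$ solves \eqref{eq:v0}--\eqref{eq:y}.
\end{lemma}

\begin{proof}
The terms without $\varphi$ are continuous, because $A\rho\to0$ as $\rho\to0$. The terms with $\varphi$ vanish near any point where $m<0$, or where $m=0$ and $\nu>0$. They are continuous where $m>0$, since $v\mapsto\|v\|_r^{-1/2}v$ is continuous on $V^r$.

It remains to show that they tend to $0$ as $U\to U^*$, when $m^*=\nu^*=0$. We may assume $0\le\nu<m$. The terms $g_jv_j$ and $m^2\gamma'(\tau)$ tend to $0$, and so does $m^2|X(y/m)|\le m(m+|y|)$. The other two are bounded by $CA(m+|m[y/m]|)$. If $U^*=0$, this is at most $CA\rho$, which tends to $0$. If $U^*\ne0$, then $A$ stays bounded, while
\[
|m[y/m]|\le|y-y^*|+|m[y^*/m]|\to0
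\]
by dominated convergence. So $\mathcal G$ is continuous.

For $u=\mathcal TU\in V^s$, let $\dot c$ stand for the right hand side of \eqref{eq:c}, and define
\begin{equation}\label{eq:F}
F(u)=(1-\chi)(\curl u)u+(\curl Y_c)b+\psi_{\dot c}+S\mathcal G(U)-\sum_{j=1}^N(I-JRP)Q(g_jv_j).
\end{equation}
Each term is supported in $\omega$; for the second one, this is because $\curl Y_c=\curl\psi_c$. The map $F:V^s\to H^r$ is continuous and $F(0)=0$.

Since $b$ vanishes on $D$, we have $(\curl u)b=(\curl w)b+(\curl Y_c)b$. Therefore
\[
PF(u)-P(u\cdot\nabla u)=-\B(b,w)-\sum_{j=1}^N\Pi Q(g_jv_j)+Y_{\dot c}+S\mathcal G(U).
\]
As $\sum_j\Pi(\zeta_jv_0)=v_0$, the first two terms on the right are the sum of the right hand sides of \eqref{eq:v0}--\eqref{eq:vj}. Thus \eqref{eq:euler} reads $\d_tu=\mathcal T\mathcal G(U)$. We conclude by integrating in time and using the injectivity of $\mathcal T$ on $\mathcal X^r$.
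\end{proof}

Equations \eqref{eq:c} and \eqref{eq:y} are designed for the following computation. Consider a solution on an interval where $m>0$ and $m\ge2\nu$, and set
\[
z=y/m,\qquad e=c-m\gamma(\tau).
\]
Then $\dot z=AK(\nu/m)([z]-z)+mX(z)$. Lemma~\ref{lem:clock} and the inequality $\langle z,[z]-z\rangle\le0$ give the first two relations below, and the third one follows from \eqref{eq:m}--\eqref{eq:c}:
\begin{equation}\label{eq:regime}
\dot\tau=m,\qquad\frac{d}{dt}|z|\le m(1+|z|),\qquad\dot e=-Ae.
\end{equation}

\section{Proof of Theorem~\ref{thm:main}: extinction by transport}\label{sec:proof}

\subsection{Strategy}\label{sec:strategy}
The proof rests on three lemmas. The first one bounds the growth of the pieces in terms of the phase, however large the damping coefficients are.

\begin{lemma}\label{lem:growth}
There exist $C_0,C_1\ge1$, independent of $\Lambda,L,K,M$, such that every solution satisfies the following, for $k\in\{r,s\}$.
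\begin{itemize}
\item[$(i)$] On an interval where all the $g_j$ vanish, $|\dot E_k|\le C_0(E+|c|)E_k$.
\item[$(ii)$] If $m>0$ and $m\ge2\nu$ on $[t,t']$, then
\begin{equation}\label{eq:growth}
E_k(t')+\sum_{j=0}^N\int_t^{t'}g_j\|v_j\|_k\le C_1^{1+\tau(t')-\tau(t)}\exp\Big(C_0\int_t^{t'}(E+|c|)\Big)E_k(t).
\end{equation}
\end{itemize}
\end{lemma}

The second one states that two periods of the flow extinguish all the pieces, provided that the flow dominates them.

\begin{lemma}\label{lem:flush}
There exist $\eps\in(0,1]$ and $\Lambda\ge1$, independent of $L,K,M$, with the following property. Consider a solution on $[t_a,t_b]$ such that $m>0$ and $m\ge2L\nu$. Assume that
\[
\tau(t_a)=\ell\in\Z,\qquad\tau(t_b)=\ell+2,\qquad\int_{t_a}^{t_b}(E+|e|)\,dt\le\eps.
\]
Then $E(t_b)=0$.
\end{lemma}

We fix these values of $\eps$ and $\Lambda$, and then
\begin{equation}\label{eq:constants}
L=4C_1,\quad K=\max\Big(4LC_1,\frac{8C_1}\eps\Big),\quad M=\max\big(4C_0,\,4\log C_1,\,1+\sup|\gamma'|\big).
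\end{equation}
The third lemma applies to arbitrary initial states.

\begin{lemma}\label{lem:apriori}
Consider a solution on $[0,T)$, $0<T\le\infty$, such that $E>0$ on $[0,T)$. Then $T<\infty$. Moreover, for $t<T$ and $k\in\{r,s\}$,
\begin{equation}\label{eq:apriori}
\rho(t)\le\Gamma\rho(0),\qquad E_k(t)+\sum_{j=0}^N\int_0^tg_j\|v_j\|_k\le\Gamma E_k(0),
\end{equation}
where $\Gamma$ depends only on $\rho(0)$, in a nondecreasing way.
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:growth}}
By \eqref{eq:b}, for each index $i$,
\[
\|b\|_r\|v_i\|_k+\|b\|_k\|v_i\|_r\le C(E+|c|)E_k.
\]
Hence $(i)$ follows from \eqref{eq:energy}.

For $(ii)$, let $C_*\ge1$ bound the operator norm of $I-\Pi Q$, and the sum of the norms of the operators $v\mapsto\Pi(\zeta_iv)$, on $W^r$ and on $W^s$. Assume first that all the coefficients but one, say $g_j$, vanish on $[t,t']$. The equation for $v_j$ then has no source term, so Lemma~\ref{lem:damped} applies to it. The sources in the other equations have total norm at most $C_*g_j\|v_j\|_k$. By \eqref{eq:energy} and \eqref{eq:damped}, the Lyapunov functional $\mathcal V=E_k+C_*\|v_j\|_k$ satisfies
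\[
\mathcal V(t'')+\int_t^{t''}g_j\|v_j\|_k\le\mathcal V(t)+C_0\int_t^{t''}(E+|c|)\mathcal V,\qquad t\le t''\le t'.
\]
Gronwall's lemma gives \eqref{eq:growth}, with $1+C_*$ in place of the power of $C_1$.

In general, $\tau$ is increasing by \eqref{eq:regime}. Choose, periodically, one point in each gap between consecutive windows. This cuts $[t,t']$ into at most $(N+2)(1+\tau(t')-\tau(t))$ intervals of the previous type. The result follows with $C_1=(1+C_*)^{N+2}$.\qed

\subsection{Proof of Lemma~\ref{lem:flush}}
Both cut-off factors are equal to $1$, and \eqref{eq:regime} holds. Moreover
\begin{equation}\label{eq:bsplit}
b=\dot\tau\,\chi Y_{\gamma(\tau)}+\chi(w+Y_e).
\end{equation}
Since $\eps\le1$, the integral $\int_{t_a}^{t_b}\|b\|_r$ is bounded by a constant $C_2$ which depends only on the objects of Section~\ref{sec:prelim}.

\smallbreak
\noindent{\bf $\bullet$ Step 1: $v_j$ is zero at the end of each window of index $j$.} During such a window, Lemma~\ref{lem:damped} applies to $v_j$. As long as $a=\|v_j\|_r$ is positive,
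\begin{equation}\label{eq:sublinear}
\dot a\le C\|b\|_ra-\Lambda\beta_j(\tau)\dot\tau\,(a^{1/2}+a^{3/2}).
\end{equation}
Hence
\[
\frac{d}{dt}\arctan\sqrt a\le C\|b\|_r-\frac\Lambda2\beta_j(\tau)\dot\tau.
\]
We choose $\Lambda$ so that $\Lambda\int_{I_j}\beta_j>\pi+2CC_2$ for all $j$. Then $a$ vanishes during the window, and it remains zero until the end of the window.

\smallbreak
\noindent{\bf $\bullet$ Step 2: the first period.} For $j\ge1$, the equation for $v_j$ has a source only during the windows of index $0$. So $v_j$ remains zero from the end of its window until the end of the period. In particular, $v_1=\dots=v_N=0$ when $\tau=\ell+1$, and also when $\tau=\ell+2$.

\smallbreak
\noindent{\bf $\bullet$ Step 3: the second period.} By Step~1, $v_0$ is zero at the end of the window $I_0+\ell+1$. It suffices to show that the source in \eqref{eq:v0} vanishes from then on.

Let $\Psi$ be the flow of $b$. Let $j\ge1$, and let $t'<t$ be such that $\tau(t')\in I_0+\ell+1$ and $\tau(t)\in I_j+\ell+1$. Since $\Phi(\tau(t'))=\mathrm{Id}$, formula \eqref{eq:bsplit} and Gronwall's lemma yield
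\[
\sup_{x\in\overline\Omega}|\Psi(t,t')x-\Phi(\tau(t))x|\le C\int_{t'}^t(E+|e|)\le C\eps.
\]
By Lemma~\ref{lem:flow}, we can choose $\eps$ so small that $\Psi(t,t')(\supp\zeta_j)$ lies in a fixed compact subset of $\omega_1$. Also, $\Psi$ leaves the points of $\overline D\subset\omega_1$ fixed.

Let $\tilde v_j$ solve \eqref{eq:vj} without the term $-g_jv_j$, with value $0$ when $\tau=\ell+1$. Its source is $P\xi$, where
\[
\xi=(I-JRP)(\zeta_jg_0v_0).
\]
This field is supported in $\supp\zeta_j\cup\overline D$, and it vanishes outside the window of index $0$. By Lemma~\ref{lem:linear}, $\tilde v_j(t)$ is the Leray projection of a field supported in $\omega_1$. It is therefore a gradient in $\mathcal O$.

Now $v_j=\tilde v_j$ until the window of index $j$ begins. During that window, $v_j=\exp(-\int g_j)\,\tilde v_j$ until $v_j$ vanishes. So $v_j(t)$ is a gradient in $\mathcal O$ as well. Lemma~\ref{lem:operators} and $Rv_j=0$ give $\Pi Qv_j=v_j$, and the source in \eqref{eq:v0} is zero.\qed

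\subsection{Proof of Lemma~\ref{lem:apriori}}
We write $\rho_0=\rho(0)$. In this proof, $C$ may depend on the constants \eqref{eq:constants}, and $\Gamma\ge1$ denotes various nondecreasing functions of $\rho_0$. By the choice of $M$,
\begin{equation}\label{eq:A}
C_0(E+|c|)\le A/4,\qquad |m|\log C_1\le A/4.
\end{equation}
Let $t_1$ be the first time at which $m\ge L\nu$, with $t_1=T$ if there is none.

\smallbreak
\noindent{\bf $\bullet$ Step 1: the amplitude builds up.} On $[0,t_1)$ all the $g_j$ vanish. By Lemma~\ref{lem:growth}~$(i)$ and \eqref{eq:A}, we have $|\dot\nu|\le A\nu/4$. Since $K\ge2L$, we also have $\dot m\ge LA\nu$. Thus, for $t<t_1$,
\[
L\int_0^tA\nu\le L\nu(t)+|m(0)|\le L\nu(0)+|m(0)|+\frac L4\int_0^tA\nu.
\]
Hence $\int_0^{t_1}A\nu\le2\rho_0$, and $\nu+|m|\le C\rho_0$ on $[0,t_1)$.

Where $\varphi(m/\nu)\ne0$, we have $\nu<m<L\nu$, and so $m^2\le LA\nu$. Equation \eqref{eq:c} gives
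\[
|c(t)|+\int_0^tA|c|\le|c(0)|+C\int_0^tA\nu\le C\rho_0.
\]
As $A\ge1$, we get $\int_0^{t_1}(E+|c|)\le C\rho_0$. By Lemma~\ref{lem:growth}~$(i)$,
\[
\Gamma^{-1}E_k(0)\le E_k(t)\le\Gamma E_k(0),\qquad t<t_1.
\]
Since $E$ is both integrable and bounded from below on $[0,t_1)$, the time $t_1$ is finite.

It remains to bound $y$. The function $m$ is increasing on $[0,t_1)$. Once it is nonnegative, the ratio $\lambda=m/\nu$ lies in $[0,L)$ and satisfies
\[
\dot\lambda\ge A\big(K-\tfrac54\lambda\big)\ge A.
\]
Therefore $\int_0^{t_1}\varphi(m/\nu)A\le L$. By \eqref{eq:y} and Lemma~\ref{lem:clock},
\[
\frac{d}{dt}|y|\le(K+1)\varphi(m/\nu)A|y|+LA\nu,
\]
so $|y|\le C\rho_0$. This proves \eqref{eq:apriori} on $[0,t_1)$. From now on we assume $t_1<T$.

\smallbreak
\noindent{\bf $\bullet$ Step 2: the amplitude remains dominant.} Set $\theta(t)=\int_{t_1}^tA$. Suppose that $m\ge2\nu$ on $[t_1,t]$. By \eqref{eq:regime}, \eqref{eq:growth} and \eqref{eq:A},
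\[
\nu(t)\le C_1\exp\Big(\frac{\theta(t)-\theta(t')}2\Big)\nu(t'),\qquad t_1\le t'\le t.
\]
We integrate \eqref{eq:m} and use this lower bound on $\nu(t')$:
\begin{align*}
m(t)&=\exp(-\theta(t))\,m(t_1)+K\int_{t_1}^t\exp\big(\theta(t')-\theta(t)\big)\nu(t')A(t')\,dt'\\
&\ge\frac{\nu(t)}{C_1}\Big(L\sigma+\frac{2K}3(1-\sigma)\Big),\qquad\text{where }\sigma=\exp\Big(-\frac32\theta(t)\Big).
\end{align*}
The right hand side is at least $L\nu(t)/C_1=4\nu(t)$. By continuity, $m\ge2\nu$ on the whole of $[t_1,T)$, and \eqref{eq:regime} holds there. When $\theta\ge1$ we have $\sigma\le1/4$, so that
\begin{equation}\label{eq:dominant}
m\ge\frac K{2C_1}\nu\ge2L\nu\qquad\text{as soon as }\theta\ge1.
\end{equation}

\smallbreak
\noindent{\bf $\bullet$ Step 3: the phase stays bounded.} Let $\tau_1=\tau(t_1)$. Since $A\ge m$, we have $\theta\ge\tau-\tau_1$. By \eqref{eq:regime} and $A\ge1$,
\begin{equation}\label{eq:e}
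\int_t^T|e|\le|e(t)|\le|e(t_1)|\exp(\tau_1-\tau(t)),\qquad |e(t_1)|\le C\rho_0.
\end{equation}
Let $\ell$ be the smallest integer such that $\ell\ge\tau_1+1+\log_+(2|e(t_1)|/\eps)$. Suppose that $\tau$ reaches $\ell+2$. On the interval where $\ell\le\tau\le\ell+2$, the bounds \eqref{eq:dominant} and \eqref{eq:e} give
\[
\int(E+|e|)\,dt\le\frac{2C_1}K\int m\,dt+\frac\eps2=\frac{4C_1}K+\frac\eps2\le\eps.
\]
Lemma~\ref{lem:flush} then contradicts $E>0$. Consequently
\[
\int_{t_1}^Tm\le\ell+2-\tau_1\le\Gamma,\qquad\int_{t_1}^T(E+|c|)\le C\int_{t_1}^T(m+|e|)\le\Gamma.
\]
Together with \eqref{eq:growth} and Step~1, this proves the second estimate in \eqref{eq:apriori}. It also gives $\nu\le\Gamma\nu(t_1)\le\Gamma m(t_1)$ on $[t_1,T)$, and then $m\le\Gamma m(t_1)$ by \eqref{eq:m}. Next, $|c|\le|e|+Cm$. Finally, \eqref{eq:regime} yields $1+|z|\le\Gamma(1+|z(t_1)|)$, whence
\[
m+|y|=m(1+|z|)\le\Gamma\big(m(t_1)+|y(t_1)|\big).
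\]
The first estimate in \eqref{eq:apriori} follows.

\smallbreak
\noindent{\bf $\bullet$ Step 4: $T$ is finite.} Assume that $T=\infty$. Then $\tau$ increases strictly to a finite limit $\tau_\infty$, and $E$, $|c|$ and $\|b\|_r$ are integrable on $[t_1,\infty)$. Choose $t_2$ such that $\theta(t_2)\ge1$ and such that $[\tau(t_2),\tau_\infty)$ either meets no window or lies in a single window, of index $j$.

Suppose that it meets no window, or that $v_j$ vanishes at some time after $t_2$. Then all the $g_i$ vanish for large $t$, by Lemma~\ref{lem:damped}. Lemma~\ref{lem:growth}~$(i)$ shows that $E$ is bounded from below, which contradicts its integrability.

Otherwise $a=\|v_j\|_r$ is positive and satisfies \eqref{eq:sublinear} on $[t_2,\infty)$. In particular,
\[
\frac{d}{dt}\sqrt a\le C\|b\|_r\sqrt a-\frac\Lambda2\beta_j(\tau)\dot\tau.
\]
We integrate from $t$ to $\infty$, using an integrating factor. There is $\delta>0$ such that
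\[
\sqrt{a(t)}\ge4\delta\int_{\tau(t)}^{\tau_\infty}\beta_j\ge\delta\,(\tau_\infty-\tau(t))^2,\qquad t\ge t_2.
\]
We now use the term $E^{1/5}$ in the definition of $\nu$:
\[
\dot\tau=m\ge\nu\ge a^{1/5}\ge\delta^{2/5}(\tau_\infty-\tau)^{4/5}.
\]
As for \eqref{eq:ode}, the quantity $\tau_\infty-\tau$ must vanish in finite time. This is impossible, since $\tau$ is strictly increasing.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
We take the feedback \eqref{eq:F}. By Lemma~\ref{lem:feedback}, we may work with \eqref{eq:v0}--\eqref{eq:y}.

\smallbreak
\noindent{\bf $\bullet$ The set $\{E=0\}$.} If $E$ vanishes at some time, then it vanishes at all later times. Indeed, suppose that $E(t_0)=0$ and $E>0$ on $(t_0,t']$. Apply \eqref{eq:apriori} with initial time $t\in(t_0,t')$, and let $t\to t_0$. This gives $E(t')=0$, a contradiction.

When $E=0$, we have $\rho=|m|+|c|+|y|$. Equations \eqref{eq:m}--\eqref{eq:y}, Lemma~\ref{lem:clock} and \eqref{eq:constants} give, as long as $\rho>0$,
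\begin{equation}\label{eq:final}
\dot\rho\le-A\rho+(1+\sup|\gamma'|)\rho^2\le-\rho^{1/2}.
\end{equation}
So $\rho$ is nonincreasing, reaches $0$ in finite time, and remains there.

\smallbreak
\noindent{\bf $\bullet$ Local existence and uniqueness.} Let $U^0\in\mathcal X^s$. Assume first that $E=0$ at $U^0$. By the above, the problem reduces to \eqref{eq:m}--\eqref{eq:y} with $\nu=0$. If $U^0=0$, the only solution is zero. If $U^0\ne0$, the sign of $m$ is locally preserved. The right hand side is locally Lipschitz on $\{m>0\}$, and on $\{m\le0\}$ it coincides with $-A(m,c,y)$, which is locally Lipschitz away from $0$. In both cases the Cauchy--Lipschitz theorem applies.

Assume now that $E>0$ at $U^0$. In a neighborhood of $U^0$ in $\mathcal X^r$, the right hand sides of \eqref{eq:m}--\eqref{eq:y} are Lipschitz, and at most one coefficient, say $g_j$, is not identically zero. If $v_j\ne0$ at $U^0$, this coefficient is Lipschitz too. If $v_j=0$ at $U^0$, then by Lemma~\ref{lem:damped}, $v_j$ remains zero for a short time, both for our system and for the one in which $g_j$ is replaced by $0$. The two systems then have the same local solutions. We may therefore assume that all the $g_j$ are Lipschitz near $U^0$ in $\mathcal X^r$.

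We use the usual iteration. The field $b$, the terms containing the $g_j$, and the right hand sides of \eqref{eq:m}--\eqref{eq:y} are evaluated at the previous iterate, and Lemma~\ref{lem:linear} provides the next one. Its components lie in $W^s$, because $R\B(b,\cdot)=0$. By \eqref{eq:energy}, on a short time interval, the iterates are bounded in $\mathcal X^s$ and uniformly Lipschitz in time with values in $\mathcal X^r$. Since
\[
\|\B(b-\tilde b,v)\|_r\le C\|b-\tilde b\|_r\|v\|_s,
\]
estimate \eqref{eq:energy} with $k=r$ shows that the scheme is a contraction in $\cont^0_t\mathcal X^r$. The same estimate gives uniqueness. The limit is bounded in $\mathcal X^s$, hence continuous in $\mathcal X^s$ by Lemma~\ref{lem:linear}.

\smallbreak
\noindent{\bf $\bullet$ Global existence.} Suppose that the maximal solution is defined on $[0,T^*)$ with $T^*<\infty$. By \eqref{eq:apriori} and \eqref{eq:final}, $U$ is bounded in $\mathcal X^s$ and each $g_jv_j$ belongs to $L^1(0,T^*;V^s)$. By Lemma~\ref{lem:linear}, each $v_j$ has a limit in $V^s$ as $t\to T^*$. The derivatives of $m$, $c$ and $y$ are bounded by $CA\rho$, which is bounded. So $U$ has a limit in $\mathcal X^s$, and the solution can be continued. This contradiction proves $(i)$.

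\smallbreak
\noindent{\bf $\bullet$ Extinction and stability.} By Lemma~\ref{lem:apriori}, $E$ vanishes at some finite time. Then $(ii)$ follows from \eqref{eq:final}. Finally, \eqref{eq:apriori} and \eqref{eq:final} give, for all $t\ge0$,
\[
\|u(t)\|_s\le C\big(E_s(t)+\rho(t)\big)\le C\,\Gamma\big(E_s(0)+\rho(0)\big)\le C\,\Gamma\big(\|u_0\|_s+\|u_0\|_s^{1/5}\big).
\]
The factor $\Gamma$ is bounded when $\|u_0\|_s\le R_0$. This proves $(iii)$.\qed

\section{Proof of Proposition~\ref{prop:sharp}: the obstructions}\label{sec:sharp}

Let $\Psi(t)$ be the flow of $u$ starting at time $0$. It preserves each component $\Sigma$ of $\d\Omega$. For a smooth loop $\mathcal C\subset\Sigma$, Kelvin's theorem reads
\[
\frac{d}{dt}\oint_{\Psi(t)\mathcal C}u\cdot dx=\oint_{\Psi(t)\mathcal C}f\cdot dx.
\]
If $\omega$ misses $\Sigma$, the right hand side is zero, and $(i)$ follows. Data which violate this constraint do exist: take $u_0=P\xi$, where $\xi$ is smooth and has nonzero circulation along an embedded loop in $\Sigma$.

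Since $s>d/2+2$, the matrix $\curl u$ is of class $\cont^1$ in $(t,x)$. As long as $\Psi(t)x_0$ stays outside $\overline\omega$, the function $t\mapsto\curl u(t,\Psi(t)x_0)$ solves a linear homogeneous differential equation, so it does not vanish. As $u(T)=0$, the trajectory of $x_0$ must reach $\overline\omega$ by time $T$. This gives $(ii)$.\qed

\section{Comments and open problems}\label{sec:open}

\subsection{Boundary feedback}
The controls in \cite{Co99,Gl05} act on the boundary, whereas ours is a force. In $\Omega\setminus\overline\omega$, our solutions satisfy the unforced Euler equations, and the fluid contained in $\omega$ plays the role of an autonomous dynamic controller attached to the interface. We do not obtain a law which gives the normal velocity and the incoming vorticity as functions of the state outside $\omega$ alone. Whether such a law can produce extinction in finite time is not settled here.

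\subsection{Simpler laws}
The feedback \eqref{eq:F} is nonlocal, involves one derivative of $u$, and uses infinitely many modes inside $D$. We make no claim about its robustness to measurement errors. It would be interesting to know whether Theorem~\ref{thm:main} holds with a law closer to the pointwise damping of \cite{BCE}, and whether the exponent $1/5$ in $(iii)$ can be raised to $1$.

\end{document}
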